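# Unitarity and Hecke algebra correspondences for classical and metaplectic p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For symplectic, odd special orthogonal, unitary and metaplectic groups over any p-adic field, we prove that the correspondence with graded Hecke algebra modules preserves unitarizability in every Bernstein block. The proof uses no types. It follows that the Aubert–Zelevinsky involution preserves unitarizability for these groups, and that Tadić's preservation and independence questions have positive answers. We also obtain an explicit bijection between the genuine unitary dual of Mp(2n) and the unitary duals of the two forms of SO(2n+1). For an arbitrary reductive p-adic group, we reduce the first two statements to the unitarizability of the Aubert–Zelevinsky duals of discrete series.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with $p=2$ allowed. In this paper a *classical group* is $\mathrm{Sp}(2n)$, $\mathrm{SO}(V)$ with $\dim V$ odd, $\mathrm U(V)$, or $\mathrm{Mp}(2n)$. It need not be quasi-split. As in [CL], $\mathrm{Mp}(2n)$ is the eightfold cover attached to a fixed additive character, and its representations are genuine.

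Let $\pi$ be an irreducible representation with cuspidal support $(M,\sigma_\lambda)$, where $\sigma$ is unitary and the twist $\lambda$ is real. The part of the Jacquet module of $\pi$ made of real twists of $\sigma$ gives a module $\mathsf F\pi$ over a twisted graded Hecke algebra $\mathbb H$ (§3). For a classical group, $\mathbb H$ is a tensor product of graded Hecke algebras of types A and B. It carries its usual star operation.

**Theorem A.** *An irreducible representation $\pi$ of a classical group is unitarizable if and only if $\mathsf F\pi$ is unitarizable.*

For a unitary cuspidal representation $\rho$ of a general linear group, put $\rho_x=\rho|\det|^x$. Let $\rho^*$ be its contragredient, or its conjugate contragredient in the unitary case.

Let $\sigma_0$ be the classical factor in the cuspidal support of $\pi$. The *Jantzen component* $\pi_\rho$ [Ja] is the irreducible representation, supported on $\sigma_0$ and the real twists of $\rho,\rho^*$, such that $\pi\hookrightarrow\theta\rtimes\pi_\rho$ for some $\theta$ whose support contains no such twist. If $\rho\simeq\rho^*$, let $m(\rho,\sigma_0)$ be the unique $m\ge0$ for which $\rho_m\rtimes\sigma_0$ is reducible.

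**Theorem B.** *For classical groups:*

1. *The Aubert–Zelevinsky involution preserves unitarizability.*
2. *$\pi$ is unitarizable if and only if all its Jantzen components are.*
3. *Suppose $m(\rho,\sigma_0)=m(\rho',\sigma_0')$, where the two series of groups and the two fields may differ. Then the categories of finite length representations supported on the two lines are equivalent. The equivalence respects parabolic induction, Jacquet functors, temperedness and unitarizability.*

Write $\pi^{\rm Mp}(\phi,\chi)$ and $\pi^{\rm SO}(\phi,\chi)$ for the local Langlands correspondences of $\mathrm{Mp}(2n)$ and of the split and non-split groups $\mathrm{SO}(V^\pm)$, $\dim V^\pm=2n+1$. Here $\chi$ is a sign-valued function on the distinct symplectic irreducible summands $\rho\boxtimes S_a$ of $\phi$. Put
$$\eta_\phi(\rho\boxtimes S_a)=\begin{cases}-1&\text{if $\rho$ is the trivial character,}\\ \phantom{-}1&\text{otherwise.}\end{cases}$$

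**Theorem C.** *The map*
$$\pi^{\rm Mp}(\phi,\chi)\longmapsto\pi^{\rm SO}(\phi,\chi\eta_\phi)$$
*is induced by an equivalence of finite length categories that commutes with parabolic induction. It restricts to a bijection from the genuine unitary dual of $\mathrm{Mp}(2n)$ onto the disjoint union of the unitary duals of $\mathrm{SO}(V^+)$ and $\mathrm{SO}(V^-)$.*

If $\phi$ is trivial on inertia, $\eta_\phi$ is the root number character $\nu_\phi$ of Chen and Li [CL]. Thus Theorem C extends their formula from two Bernstein blocks to all blocks.

For a Levi subgroup $L\supset M$, let $\mathcal C^L$ be the category of finite length representations of $L$ whose constituents have cuspidal support $(M,\sigma_\lambda)$ with $\lambda$ real.

**Theorem D.** *Let $G$ be any connected reductive group over $F$, and fix $(M,\sigma)$. The following statements, each taken for all $L\supset M$, are equivalent.*

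- *An irreducible $\pi\in\mathcal C^L$ is unitarizable if and only if $\mathsf F\pi$ is.*
- *The Aubert–Zelevinsky involution preserves unitarizability in $\mathcal C^L$.*
- *The Aubert–Zelevinsky duals of the discrete series in $\mathcal C^L$ are unitarizable.*

### Previous results

Barbasch and Moy [BM] proved the Hecke algebra criterion for Iwahori-spherical representations of split groups. Barbasch–Ciubotaru [BC] and Ciubotaru [Ci] extended it to blocks possessing a suitable type. For odd $p$, types for the linear classical groups exist [MS], so those methods may reach the corresponding cases of Theorems A and B. I do not know a reference where this is done.

Equivalences of categories without types are due to Heiermann [He] and Solleveld [So3]. Opdam and Solleveld [OS] showed that in many cases they preserve Hermitian duals. This does not determine whether they preserve positivity.

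For $\mathrm{Mp}(2n)$, Gan–Savin [GS2] and Takeda–Wood [TW] treated the two blocks containing the Weil representation. Heiermann and Wu [HW] obtained an equivalence of categories with $\mathrm{SO}(V^\pm)$ for all blocks. What Theorem C adds is unitarity, together with the formula for all enhanced parameters.

The duals of tempered representations were known to be unitarizable for quasi-split classical groups and for metaplectic groups, by global methods [Ar, AGIKMS, Li2]. Statements B(2) and B(3) were raised by Tadić [Ta2]. Unitarizability has been classified for split $\mathrm{Sp}$ and odd $\mathrm{SO}$ in corank at most four [Ta2, LLW], in good parity [AM], and in purely bad parity [Lo].

### Method and scope

We construct a Hecke-algebra-valued Hermitian form on a localization of Bernstein's projective generator. Vogan's deformation of signatures [Vo], used as in [BM], and the abstract Selberg principle reduce the comparison of positivity to one sign for each discrete series. We compute these signs using complementary series of larger classical groups.

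Theorem D uses no endoscopy. Theorems A and B use it only through the known half-integrality of $m(\rho,\sigma_0)$. Theorem C, like [CL], takes the local Langlands correspondences and their character identities as inputs.

We do not prove Theorem A for even orthogonal, quaternionic or exceptional groups, and we do not classify the unitary modules of $\mathbb H$.

## 2. Notation and standard results

In §§2–6, $G$ is a connected reductive group over $F$ or a Levi subgroup of $\mathrm{Mp}(2n)$. Parabolic induction $i_Q$ and Jacquet functors $r_Q$ are normalized.

We freely use the geometric lemma, second adjointness, Casselman's criteria, standard intertwining operators [Wa], and the Knapp–Stein dimension theorem. For these results and those below in the metaplectic case, see [BJ, Li1, Li2, Luo2, HW].

Fix a special maximal compact subgroup $K_0$, a semistandard Levi subgroup $M$, and an irreducible unitary cuspidal representation $\sigma$ of $M$. Put $\mathfrak a=\mathfrak a_M=X^*(M)\otimes\mathbb R$. A Weyl-invariant inner product lets us regard roots as linear functions on $\mathfrak a$. Let $\mathcal P(M)$ be the set of parabolic subgroups with Levi factor $M$, and let $W_\sigma$ be the stabilizer of $\sigma$ in $W(M)=N_G(M)/M$. Write $\mathcal C=\mathcal C^G$.

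**(I1) Rank one** ([Si]; [HW, §2]). For a reduced root $\alpha$, let $J_\alpha$ be the rank one intertwining operator for $\sigma_\lambda$. Let $j_\alpha=J_{-\alpha}J_\alpha$. This is a scalar function of $x=\alpha(\lambda)$, positive on the imaginary axis away from its poles. There are two possibilities.

- The operator $J_\alpha$ is holomorphic and invertible at every real $x$.
- The reflection $s_\alpha$ lies in $W_\sigma$, and the rank one representation induced from $\sigma$ is irreducible. The only real pole of $J_\alpha$ is a simple pole at $0$, and
$$j_\alpha(x)=u_\alpha(x)\,\frac{x^2-k_\alpha^2}{x^2},$$
where $k_\alpha>0$ and $u_\alpha$ is holomorphic and nonzero along $\mathbb R$.

Let $\Sigma$ be the set of roots of the second kind. Up to rescaling it is a root system. Denote its Weyl group by $W$.

**(I2) Langlands classification** ([BW, XI.2]). A standard module $i_Q(\tau_\nu)$ contains its Langlands quotient once. Every other constituent has Langlands exponent of norm less than $|\nu|$. The standard module is irreducible when the long intertwining operator is invertible. In particular, $i_Q(\tau_{t\nu})$ is irreducible for $t>0$ outside a discrete set.

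**(I3) Harmonic analysis** ([BDK, Kaz]). Suppose a linear functional on the Grothendieck group is supported on finitely many Bernstein components and is regular on induced families. Then it is the trace of a test function. A test function with all traces zero has all regular orbital integrals zero. Characters are locally integrable.

**(I4) Duality** ([Au]). For irreducible $\pi$, the class
$$\hat\pi=\pm\sum_{Q=LU\ \mathrm{standard}}(-1)^{\dim\mathfrak a_L}\,i_Qr_Q\pi$$
is irreducible, with the same cuspidal support. For $\pi\in\mathcal C$ and $P\in\mathcal P(M)$, one has $r_P\hat\pi=r_{\bar P}\pi$ in the Grothendieck group.

## 3. The equivalence of categories

For linear groups, the equivalence in this section is a form of the results of [He, So3]. We give a proof because we need explicit operators, also for $\mathrm{Mp}(2n)$.

### 3.1 Operators

Fix $P\in\mathcal P(M)$. It determines a positive system $\Sigma^+$. We have $W_\sigma=W\rtimes\Gamma$, where $\Gamma$ is the stabilizer of $\Sigma^+$.

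Put
$$q_\alpha=\sqrt{j_\alpha}\quad(\alpha\notin\Sigma),\qquad q_\alpha=\frac{x+k_\alpha}{x}\sqrt{u_\alpha}\quad(\alpha\in\Sigma).$$
The square roots are defined near $\mathbb R$ and are positive at $0$. Let $\mathcal N_{P'|P}(\lambda)$ be $J_{P'|P}(\lambda)$ divided by the product of the $q_\alpha(\alpha(\lambda))$ over the reduced roots of $P$ that are not roots of $P'$. Then
$$\mathcal N_{P''|P'}\mathcal N_{P'|P}=\mathcal N_{P''|P},\qquad \mathcal N_{P'|P}(\lambda)^*=\mathcal N_{P|P'}(-\bar\lambda).$$
Near $\mathfrak a$, the only poles are simple ones along $\alpha=-k_\alpha$, for the $\alpha\in\Sigma$ occurring in the product.

For $w\in W_\sigma$, choose a representative $g\in K_0$ and a unitary isomorphism $A:g\sigma\to\sigma$. On meromorphic sections $f(\lambda)\in i_P(\sigma_\lambda)$ define
$$(n_wf)(w\lambda)(y)=A\big(\mathcal N_{g^{-1}Pg|P}(\lambda)f(\lambda)\big)(g^{-1}y).$$
These operators commute with $G$. They form an extension of $W_\sigma$ by the unit circle.

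For $\alpha\in\Sigma$, the irreducibility in (I1) gives a unique lift $n_\alpha$ of $s_\alpha$ with $n_\alpha f=f$ on the hyperplane $\alpha=0$. Evaluation at $\lambda=0$ shows that these lifts generate a normal subgroup isomorphic to $W$. We use these lifts for $W$ and choose any lifts for $\Gamma$.

Let $\Omega\subset\mathfrak a$ be finite and stable under $W_\sigma$ and $-1$. We use the following notation.

- $R$ is the ring of holomorphic germs at $\Omega\subset\mathfrak a_{\mathbb C}$, and $\mathcal K$ is the ring of meromorphic germs.
- $\Pi$ is the space of germs at $\Omega$ of holomorphic sections of $i_P(\sigma_\lambda)$, each fixed by some compact open subgroup.

The twisted crossed product $\mathcal A=\bigoplus_w\mathcal Kn_w$ acts on $\mathcal K\otimes_R\Pi$. For $\alpha$ simple in $\Sigma^+$, put
$$t_\alpha=c_\alpha n_\alpha+\frac{k_\alpha}{\alpha},\qquad c_\alpha=\frac{\alpha-k_\alpha}{\alpha}.$$
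These are Lusztig's formulas [Lu, §5]. The $t_\alpha$ satisfy the Coxeter relations of $W$, and
$$t_\alpha\varphi-s_\alpha(\varphi)t_\alpha=k_\alpha\frac{\varphi-s_\alpha\varphi}{\alpha}\qquad(\varphi\in\mathcal K).$$
This defines $t_w$ for $w\in W$. Put $t_{w\gamma}=t_wn_\gamma$ for $\gamma\in\Gamma$, and set
$$\mathbb H=\bigoplus_{w\in W_\sigma}\mathbb C[\mathfrak a_{\mathbb C}]\,t_w,\qquad \mathbb H^\circ=\bigoplus_{w\in W}\mathbb C[\mathfrak a_{\mathbb C}]\,t_w,\qquad H=\bigoplus_{w\in W_\sigma}R\,t_w.$$
Thus $\mathbb H^\circ$ is an ordinary graded Hecke algebra. Let $\mathbb W$ be the twisted group algebra spanned by the $t_w$.

The algebra $H$ preserves $\Pi$. Indeed, $n_\gamma$ has no poles. For simple $\alpha$ and $f\in\Pi$, the section $(\alpha-k_\alpha)n_\alpha f+k_\alpha f$ is holomorphic and vanishes on $\alpha=0$.

Call a parabolic subgroup $Q=LU\supset M$ *adapted* if it contains some $P'\in\mathcal P(M)$ defining the same $\Sigma^+$. Every $Q\supset M$ is $W$-conjugate to an adapted one. For such $P'$, the operator $\mathcal N_{P'|P}$ is holomorphic, invertible and $H$-linear. Hence, for adapted $Q$, we have $H_L\subset H$ and
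$$\Pi\simeq i_Q(\Pi^L)\quad\text{as }(G,H_L)\text{-modules}.\tag{3.1}$$

### 3.2 The equivalence

A *module* means a finite-dimensional right $\mathbb H$-module with real weights. It is an $H$-module whenever $\Omega$ contains its weights. Put
$$\Phi X=X\otimes_H\Pi.$$
A module is *tempered* if its weights lie in $-\sum_{\alpha\in\Sigma^+}\mathbb R_{\ge0}\,\alpha$.

**Proposition 3.1.**

1. *$\Phi$ is an equivalence from modules to $\mathcal C$. If $\mathsf F$ is its inverse, the multiplicity of $\lambda$ in $\mathsf FV$ equals that of $\sigma_\lambda$ in $r_{\bar P}V$.*
2. *For adapted $Q$, one has $\Phi(Y\otimes_{\mathbb H_L}\mathbb H)=i_Q\Phi_LY$. Restriction to $\mathbb H_L$ corresponds to the $\mathcal C^L$-part of $r_{\bar Q}$.*
3. *$V$ is tempered if and only if $\mathsf FV$ is tempered.*

*Proof.* Let $\mathfrak m$ be the radical of $R^{W_\sigma}$. For $\Omega$ large enough, put
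$$\mathsf FV=\varinjlim\mathrm{Hom}_G(\Pi/\mathfrak m^n\Pi,V).$$
This is right adjoint to $\Phi$.

Let $M^1$ be the common kernel of the unramified characters of $M$. Second adjointness identifies $\mathsf FV$ with the sum of the generalized eigenspaces of $M/M^1$ in $\mathrm{Hom}_{M^1}(\sigma,r_{\bar P}V)$ belonging to $\Omega$. So $\mathsf F$ is exact and has the stated weights.

Every irreducible object of $\mathcal C$ is a quotient of some $i_{P'}(\sigma_\lambda)$. Conjugating by $W$, we may take $P'$ adapted, and then replace it by $P$. Thus $\mathsf F$ is faithful.

It remains to prove that the unit $X\to\mathsf F\Phi X$ is an isomorphism. Both sides are right exact. Every $X$ has a presentation by modules $Y\otimes_RH$ with $Y$ finite-dimensional, and on these both sides are exact in $Y$. We may therefore take $X=\mathbb C_\lambda\otimes_RH$. Then $\Phi X=i_P(\sigma_\lambda)$, and both sides have dimension $|W_\sigma|$ by the geometric lemma.

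We prove injectivity. Let $h=\sum z_wt_w\ne0$, with $z_w\in\mathbb C$. We must find $f\in\Pi$ with $(hf)(\lambda)\ne0$.

Let $I_w$ be the operator $n_w$ without normalizing factors. Then $t_w$ is a unit of $R$ times $I_w$, plus meromorphic multiples of the $I_v$ with $v<w$. Here $<$ is the Bruhat order of $W$ on each coset $W\gamma$.

Put $C_w=Pw^{-1}P$. The dimension of $P\backslash C_w$ is the number of root hyperplanes separating the chambers of $P$ and $wP$, counted with root multiplicities. If $v<w$, then $\dim C_v<\dim C_w$. To see this, fold a minimal gallery across each reflecting hyperplane in a Bruhat chain.

Choose $w$ with $z_w\ne0$ and $\dim C_w$ maximal. Then $C_w$ misses the closure of every other $C_v$ occurring in $h$. The value $(I_vf)(\lambda)(1)$ is the continuation of an integral over $P\backslash C_v$. Take $f$ constant in the compact picture, with sufficiently small support around $Pw^{-1}$. We can arrange that this value is nonzero for $v=w$. It vanishes identically for the other $v$. This proves (1).

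Part (2) follows from (3.1) and adjunction. For (3), apply Casselman's criterion to all adapted $P'\in\mathcal P(M)$. They give the same weights, and their closed chambers fill the dominant cone of $\Sigma^+$. ∎

The usual star operation on $\mathbb H$ is the conjugate-linear anti-involution given by
$$t_w^*=t_w^{-1},\qquad x^*=-t_{w_0}\,w_0(x)\,t_{w_0},\tag{3.2}$$
where $x$ is a real linear function and $w_0$ is the longest element of $W$.

An irreducible module is semisimple over $\mathbb H^\circ$. By averaging over $\Gamma$, it is unitarizable if and only if its restriction to $\mathbb H^\circ$ is.

We need two known results about graded Hecke algebras with real parameters.

**(I5)** Irreducible tempered modules are unitarizable [So2, §7].

**(I6)** The restrictions to $\mathbb W$ of the irreducible tempered modules with real weights are linearly independent [So1, Theorem 6.5]. In particular, there are finitely many such modules.

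The theorem quoted in (I6) concerns crossed products by finite groups. It applies here because $\mathbb H$ is a direct factor of $\mathbb H^\circ\rtimes\widetilde\Gamma$ for a finite central extension $\widetilde\Gamma$ of $\Gamma$.

## 4. Transport of Hermitian forms

Define an anti-involution of $\mathcal A$ by $\varphi^\dagger(\lambda)=\overline{\varphi(-\bar\lambda)}$ and $n_w^\dagger=n_w^{-1}$. On $\Pi$ there is the $G$-invariant pairing
$$(f,g)(\lambda)=\int_{K_0}\big(f(\lambda)(k),\,g(-\bar\lambda)(k)\big)_\sigma\,dk\ \in R.$$
It is $R$-linear in $f$ and satisfies $(g,f)=(f,g)^\dagger$ and $(n_wf,n_wg)=w(f,g)$. Consequently
$$\{f,g\}=\sum_{w\in W_\sigma}(f,n_wg)\,n_w$$
is $\mathcal A$-linear in $f$, and $\{g,f\}=\{f,g\}^\dagger$.

This pairing need not take values in $H$. We correct it by putting
$$c=\prod_{\alpha\in\Sigma^+}c_\alpha,\qquad \iota=c\,n_{w_0},\qquad u=\iota\,t_{w_0},\qquad \langle f,g\rangle=\{f,g\}\,u.$$
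Let $E:\mathcal A\to\mathcal K$ be the coefficient of $t_1$ in the left $\mathcal K$-basis $(t_w)$.

**Lemma 4.1.** *The map $h^*=u^{-1}h^\dagger u$ preserves $H$ and extends (3.2). The pairing $\langle\,,\rangle$ on $\Pi$ is $H$-valued, $H$-linear in the first variable, $G$-invariant, and Hermitian for $*$. It is characterized by*
$$E(h\langle f,g\rangle)=(hf,g)\qquad(h\in H).\tag{4.1}$$

*Proof.* Direct computation gives $\iota^\dagger=\iota$ and $t_\alpha^\dagger=c_\alpha n_\alpha-k_\alpha/\alpha$. Since $c/c_\alpha$ is $s_\alpha$-invariant,
$$\iota^{-1}t_\alpha^\dagger\iota=n_{w_0}\Big(\frac{\alpha+k_\alpha}{\alpha}n_\alpha-\frac{k_\alpha}{\alpha}\Big)n_{w_0}=t_{-w_0\alpha}.$$
Also $\iota^{-1}\varphi^\dagger\iota=w_0(\varphi^\dagger)$, and the $n_\gamma$ commute with $\iota$ and $t_{w_0}$. This proves the first assertion. It also gives $u^\dagger=u$, and hence the Hermitian symmetry.

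Let $E_0(h)=E(ht_{w_0})$ be the coefficient of $t_{w_0}$. It equals $c^{-1}$ times the coefficient of $n_{w_0}$ in the basis $(n_w)$. Therefore $E(yu)=E_0(y\iota)$ is the coefficient of $n_1$ in $y$. This gives (4.1).

It also gives $E_0(h\varphi)=E_0(h)\,w_0(\varphi)$. Moreover, $E_0(t_vt_w)$ is a nonzero scalar if $vw=w_0$, and is zero otherwise. Hence
$$H\longrightarrow\mathrm{Hom}_R(H,R),\qquad h'\longmapsto E(\,\cdot\,h')\tag{4.2}$$
is bijective, and the same holds over $\mathcal K$. Since $(hf,g)\in R$ for all $h\in H$, equation (4.1) determines $\langle f,g\rangle$ and places it in $H$. ∎

A *compact idempotent* will mean the projector $e$ onto an irreducible representation of a compact open subgroup of $G$.

**Lemma 4.2.** *For a compact idempotent $e$, the Hermitian $H$-module $e\Pi$ is isometric to $H^r\mathbf p$. Here $H^r$ has a diagonal form with entries $\pm1$, and $\mathbf p$ is a self-adjoint idempotent matrix.*

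*Proof.* The module $e\Pi$ is finite over $R$, and $(\,,)$ is perfect on it. By (4.1) and (4.2), $\langle\,,\rangle$ is perfect over $H$.

By Proposition 3.1, the functor $X\mapsto X\otimes_He\Pi$ is exact on finite-dimensional modules. The algebra $H$ is finite over the central Noetherian semilocal ring $R^{W_\sigma}$. The local flatness criterion therefore shows that $e\Pi$ is projective.

The orthogonal sum of $e\Pi$ and its negative is hyperbolic. Adding the hyperbolic module on a projective complement gives a free hyperbolic module. Its form can be diagonalized with entries $\pm1$. ∎

For an invariant Hermitian form $\beta$ on a module $X$, define
$$\Phi\beta(x\otimes f,\ y\otimes g)=\beta(x\langle f,g\rangle,\ y).$$
By Lemma 4.2, the same formula identifies $\Phi(X^h)$ with $(\Phi X)^h$, where $h$ denotes the Hermitian dual. Since $\Phi$ is an equivalence, **$\beta\mapsto\Phi\beta$ is a bijection between invariant Hermitian forms, and it preserves nondegeneracy.**

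Call an irreducible $\pi\in\mathcal C$ *doubly unitary* if both $\pi$ and $\mathsf F\pi$ are unitarizable. A positive form $\beta$ on $\mathsf F\pi$ then gives a definite form $\Phi\beta$. Denote its sign by
$$\mathrm{sg}(\pi)\in\{\pm1\}.$$
Tempered irreducible representations are doubly unitary, by (I5).

The sign is multiplicative for products of groups. It is also independent of our choices. Conjugation transports all the data, and the $\mathcal N_{P'|P}$ are isometries. A change of $K_0$ conjugates the $n_w$ by a function $e^{(\lambda,y)}$ with $y$ real, which is also an isometry.

**Lemma 4.3.** *If $\pi_L\in\mathcal C^L$ is doubly unitary, every constituent of $i_Q\pi_L$ is doubly unitary and has the same sign.*

*Proof.* Take $Q$ adapted. Let $E_L:H\to H_L$ be the projection killing $H_Lt_w$ for $w\notin W_{\sigma,L}$. Apply (4.1) with $h\in H_L$. Under (3.1), it gives
$$E_L\langle f,g\rangle=\int_{K_0}\langle f(k),g(k)\rangle_L\,dk.$$

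Let $\beta_L$ be a positive form on $Y=\mathsf F\pi_L$. Let $\beta$ be the form on $Y\otimes_{H_L}H$ that corresponds to the form induced from $\Phi_L\beta_L$. The displayed identity gives
$$\beta(y\otimes h,\ y'\otimes1)=\beta_L(yE_L(h),\,y')$$
whenever $h=\langle f,g\rangle$.

These elements $h$ span a two-sided ideal. It annihilates no simple module $X$, because the pairing of $\Phi X$ with $\Phi(X^h)$ is perfect. So the ideal is $H$, and the formula holds for all $h$.

It follows that $\beta$ is the orthogonal sum of copies of $\beta_L$ on the spaces $Y\otimes t_w$, for $w\in W_{\sigma,L}\backslash W_\sigma$. Thus $\beta$ is positive, while $\Phi\beta$ is definite of sign $\mathrm{sg}(\pi_L)$. ∎

## 5. Deformation of signatures

A *test* $e$ is either a self-adjoint idempotent of $\mathbb W$ or a compact idempotent. Given $(X,\beta)$, consider the space $Xe$ with the form $\beta$ in the first case, and $e\Phi X$ with the form $\Phi\beta$ in the second. Let $d_e(X)$ be its dimension. Let $s_e(X,\beta)$ be its signature, meaning the positive index minus the negative index.

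For adapted $Q$, an $\mathbb H_L$-module $Y$ and $\nu\in\mathfrak a_L$, the modules
$$X_t=Y_{t\nu}\otimes_{\mathbb H_L}\mathbb H\qquad(t\in\mathbb R)$$
form a polynomial family on a fixed vector space. Each $d_e(X_t)$ is constant.

Suppose $X_t$ is irreducible and Hermitian for infinitely many $t$. Invariance of a Hermitian form is a system of real linear equations depending polynomially on $t$. Hence there is a nonzero polynomial family $\beta_t$ of invariant Hermitian forms. After removing common factors, $\beta_t\ne0$ for every $t$. This family is generically nondegenerate.

**Lemma 5.1.** *Let $(X^j,\beta^j)$, $j\ge0$, be the graded pieces of the Jantzen filtration at $t_0$, with their nondegenerate forms. For every test $e$ and all $t\neq t_0$ close to $t_0$,*
$$s_e(X_t,\beta_t)=\sum_j\mathrm{sign}(t-t_0)^j\,s_e(X^j,\beta^j).\tag{5.1}$$

*Proof.* This formula holds for any generically nondegenerate analytic family of finite-dimensional Hermitian forms [Vo, §3]. The Jantzen construction commutes with orthogonal direct sums of such families. This settles the tests in $\mathbb W$.

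For a compact idempotent, apply Lemma 4.2 with $\Omega$ containing the weights of $X_{t_0}$. The isometry involves finitely many germs, so it extends to a neighbourhood of $\Omega$. By holomorphic functional calculus, $\mathbf p$ acts on $X_t^r$ as an analytic family of self-adjoint idempotents. Thus $e\Phi X_t=X_t^r\mathbf p$ is an orthogonal summand of the family $X_t^r$. Its Jantzen pieces are $(X^j)^r\mathbf p=e\Phi X^j$, with the forms $\Phi\beta^j$. ∎

**Lemma 5.2.** *Suppose $\Phi X_t$ is irreducible and Hermitian for $0\le t<t_0$, and $\Phi X_0$ is doubly unitary. Then all constituents of $\Phi X_{t_0}$ are doubly unitary and have the same sign as $\Phi X_0$.*

*Proof.* Take $\beta_0$ positive. All signatures are constant on $[0,t_0)$. Apply (5.1) at $t_0$ and use $|s_e|\le d_e$. It follows that each $(-1)^j\beta^j$ is positive, and that its image under $\Phi$ is definite of sign $\mathrm{sg}(\Phi X_0)$. ∎

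Let $T$ run over the irreducible tempered modules, and fix a positive form $\beta_T$ on each. The next result is Vogan's signature theorem, with the same coefficients for both kinds of test.

**Proposition 5.3.** *For every module $X$ there are integers $b_T$, and for every nondegenerate invariant Hermitian form $\beta$ on $X$ there are integers $a_T$, such that for all tests $e$,*
$$d_e(X)=\sum_Tb_T\,d_e(T),\qquad s_e(X,\beta)=\sum_Ta_T\,s_e(T,\beta_T).$$
*The tests in $\mathbb W$ determine these integers. If $\beta$ is positive, then $a_T=b_T$ for all $T$.*

*Proof.* The last two assertions follow from (I6).

An irreducible submodule $X'$ of $(X,\beta)$ is either nondegenerate or isotropic. In the first case it splits off. In the second, replacing $X$ by $X'^\perp/X'$ changes no signature. So existence for a module follows from existence for its constituents.

Let $X$ be irreducible and not tempered. Write $\Phi X$ as the Langlands quotient of $i_Q(\tau_\nu)$, with $Q$ adapted and $\tau\in\mathcal C^L$. Let $\sigma_\mu$ be the cuspidal support of $\tau$, so that $\mu\perp\mathfrak a_L$. Call $|\mu|$ the *height* of $X$. By (I6) there are only finitely many heights. We use descending induction on the height.

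Put $X_t=\mathsf F(i_Q\tau_{t\nu})$. Its weights have squared norm $|\mu|^2+t^2|\nu|^2$. By (I2), for $t>0$ every constituent other than the Langlands quotient has greater height. The constituents of $X_0$ are tempered. Since $d_e(X_1)=d_e(X_0)$, the formula for $d_e(X)$ follows.

If $X$ is Hermitian, so is the Langlands quotient of each $X_t$ with $t>0$, because the condition on Langlands data is invariant under scaling $\nu$. Choose $\beta_t$ as above. At each $t_0>0$, the piece $X^0$ is a nonzero self-dual quotient of a standard module. It is therefore the Langlands quotient. All the other pieces have constituents of greater height.

Now use (5.1). At $t_0=1$ it expresses $\pm s_e(X,\beta)$ through $s_e(X_t,\beta_t)$ for $t$ just below $1$ and terms of greater height. The finitely many jumps in $(0,1)$ involve only terms of greater height. At $t_0=0$ it expresses the remaining signature through tempered modules. None of the coefficients depends on $e$. ∎

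## 6. The criterion for general groups

### 6.1 Two functionals determined by compact subgroups

Say that a virtual representation *vanishes on compact subgroups* if every irreducible representation of every compact open subgroup has multiplicity zero in it. The following is a form of the abstract Selberg principle [BB, Da].

**Lemma 6.1.** *Let $\ell$ be a linear functional on the Grothendieck group, supported on one Bernstein component. Suppose $\ell(i_Q(\pi\otimes\chi))$ is independent of the unramified character $\chi$, for all $Q$ and $\pi$. Then $\ell$ kills every virtual representation that vanishes on compact subgroups.*

*Proof.* By (I3), $\ell$ is the trace of a test function $f$. Fourier expansion in $\chi$ shows that the part of the constant term $f^{(Q)}$ supported outside $L^1$ has all traces zero. By (I3) and parabolic descent, the strongly regular orbital integrals of $f$ vanish on $L\smallsetminus L^1$.

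Every noncompact strongly regular element lies in $L\smallsetminus L^1$ for the Levi subgroup $L$ in which it is elliptic. Thus the orbital integrals of $f$ are supported on compact elements. The character of the given virtual representation vanishes there. The Weyl integration formula finishes the proof. ∎

For $P'\in\mathcal P(M)$, let $x_{P'}$ be the integral of $xe^{-|x|^2}$ over the chamber of $P'$. It lies in that open chamber, and $x_{\bar P'}=-x_{P'}$. For $V$ in the Bernstein component of $(M,\sigma)$, put
$$\ell_0(V)=\sum_{P'}\mathrm{length}(r_{P'}V),\qquad \ell_1(V)=\sum_{P'}\ \sum_{\omega\in r_{P'}V}(\mathrm{Re}\,\omega,\ x_{P'}).$$
Here $\omega$ runs over the constituents, with multiplicity, and $\mathrm{Re}\,\omega\in\mathfrak a$ is the exponent of $\omega$. Extend both functionals by zero to the other components.

Both satisfy the hypothesis of Lemma 6.1. For $\ell_0$ this is the geometric lemma. For $\ell_1$, the geometric lemma expresses the dependence on $\chi$ as a combination of terms
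$$\Big(\mathrm{Re}\,\chi,\ \sum_{P'\cap L=P_L}x_{P'}\Big).$$
In each term, $P'$ runs through $\mathcal P(M')$ for a conjugate $M'\subset L$ of $M$, and $P_L$ is fixed. The union of these closed chambers is invariant under translation by $\mathfrak a_L$. So the sum is orthogonal to $\mathfrak a_L$, and the term vanishes.

We record two properties.

- On $\mathcal C$, one has $\ell_0(V)=|\mathcal P(M)|\,[W(M):W_\sigma]\dim\mathsf FV$.
- For a noncuspidal discrete series $\delta\in\mathcal C$, Casselman's criterion and (I4) give $\ell_1(\delta)>0$ and $\ell_1(\hat\delta)=-\ell_1(\delta)$.

### 6.2 Duality on the Hecke algebra side

**Lemma 6.2.** *If $\pi\in\mathcal C$ is irreducible and $\mathsf F\pi$ is unitarizable, then $\mathsf F\hat\pi$ is unitarizable.*

*Proof.* Put $X=\mathsf F\pi$. Decompose the Jacquet modules in (I4) by cuspidal support. Proposition 3.1 gives
$$\mathsf F\hat\pi=\pm\sum_Q(-1)^{\dim\mathfrak a_L}\,X\otimes_{\mathbb H_L}\mathbb H,\tag{6.1}$$
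where $Q$ runs over the $\Gamma$-orbits of adapted parabolic subgroups.

On restriction to $\mathbb H^\circ$, this becomes the analogous sum for $\mathbb H^\circ$ over all adapted $Q$. Their facets subdivide the faces of the dominant cone. These faces are indexed by the sets $J$ of simple roots of $\Sigma^+$. Additivity of the Euler characteristic therefore gives
$$\mathsf F\hat\pi|_{\mathbb H^\circ}=\pm\sum_J(-1)^{|J|}X\otimes_{\mathbb H^\circ_J}\mathbb H^\circ.$$

We evaluate this sum following Kato [Kat]. With the natural maps, its terms form a complex. Over $W$, this is $X$ tensored with the augmented Coxeter complex. Its only homology consists of the elements
$$\sum_{w\in W}\det(w)\,xt_w^{-1}\otimes t_w\qquad(x\in X).$$
Looking at the $t_{w_0}$-component identifies this module with $X$ twisted by
$$t_w\mapsto\det(w)t_w,\qquad \varphi\mapsto t_{w_0}w_0(\varphi)t_{w_0}.$$
This automorphism commutes with $*$. Hence the semisimple module $\mathsf F\hat\pi|_{\mathbb H^\circ}$ is unitarizable, and so is $\mathsf F\hat\pi$. ∎

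### 6.3 Proof of Theorem D

We prove a slightly stronger statement.

**Theorem 6.3.** *The following statements, each taken for all $L\supset M$, are equivalent.*

(a) *Every discrete series in $\mathcal C^L$ has sign $+1$.*

(b) *An irreducible $\pi\in\mathcal C^L$ is unitarizable if and only if $\mathsf F\pi$ is.*

(c) *The map $\pi\mapsto\hat\pi$ preserves unitarizability in $\mathcal C^L$.*

(d) *$\hat\delta$ is unitarizable for every discrete series $\delta\in\mathcal C^L$.*

*Proof.* (a)⇒(b). By Lemma 4.3, all tempered irreducible representations have sign $+1$. Given a nondegenerate $(X,\beta)$, put $Z=\sum_T(b_T-a_T)T$. For every test,
$$d_e(X)-s_e(X,\beta)=d_e(Z).$$
If $\beta$ is positive, then $Z=0$, so $\Phi\beta$ is positive.

Conversely, suppose $\Phi\beta$ is positive. Then $\Phi Z$ vanishes on compact subgroups. Lemma 6.1 for $\ell_0$ gives $\dim Z=0$. The test $e=1\in\mathbb W$ now shows that $\beta$ is positive.

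(b)⇒(c) is Lemma 6.2, and (c)⇒(d) is immediate.

(d)⇒(a). The sign is $+1$ for $L=M$. By induction and Lemma 4.3, we may take $L=G\ne M$ and assume that all tempered irreducible representations outside the discrete series have sign $+1$.

Let $\delta$ be a discrete series. By Lemma 6.2, $X=\mathsf F\hat\delta$ has a positive form $\beta$, so $a_T=b_T$. By (6.1), $X$ equals $\kappa\,\mathsf F\delta$ plus a combination of properly induced modules, where $\kappa=\pm1$.

By Proposition 5.3 for the Levi subgroups, these induced modules agree on $\mathbb W$ with combinations of modules properly induced from tempered ones. The latter contain no discrete series. Hence the only discrete series with a nonzero coefficient $b_T$ is $\delta$, and its coefficient is $\kappa$.

Suppose $\mathrm{sg}(\delta)=-1$. Then, for every compact idempotent $e$,
$$s_e(X,\beta)=\dim e\hat\delta-2\kappa\dim e\delta.$$
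By (d), $\Phi\beta$ is definite. The formula shows that it is not positive. So it is negative, which forces $\kappa=1$ and $\dim e\hat\delta=\dim e\delta$ for all $e$. Lemma 6.1 then gives $\ell_1(\hat\delta)=\ell_1(\delta)$, a contradiction. ∎

## 7. Classical groups

### 7.1 The algebra

Up to conjugacy,
$$\sigma=\rho^{(1)\,\otimes n_1}\otimes\cdots\otimes\rho^{(r)\,\otimes n_r}\otimes\sigma_0,$$
where no two of the $\rho^{(i)}$ are isomorphic or dual to one another. The group $W_\sigma$ is a product with one factor for each $i$.

Consider one factor $\rho^{\otimes n}$, with coordinates $x_1,\dots,x_n$.

- If $\rho\not\simeq\rho^*$, the factor of $W_\sigma$ is the symmetric group. The functions $\alpha/k_\alpha$ are the $x_i-x_j$.
- If $\rho\simeq\rho^*$, it is the group of signed permutations. The functions $\alpha/k_\alpha$ are the $\pm x_i\pm x_j$, together with the $\pm x_i/m$ when $m=m(\rho,\sigma_0)>0$.

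When $m=0$, one sign change lies in $\Gamma$. In this case, choose once and for all one of the two summands of $\rho\rtimes\sigma_0$. Normalize the lift of the sign change so that at $\lambda=0$ it is induced by $+1$ on that summand and $-1$ on the other. The lifts for different factors commute, since they have commuting representatives $g$ and their operators $A$ act on different tensor factors.

We obtain
$$\mathbb H=\mathbb H_1\otimes\cdots\otimes\mathbb H_r.\tag{7.1}$$
Each factor is a graded Hecke algebra of type A, or of type B with parameters $(1,m)$, with its usual star operation. Given the choices of summands, all the generators are canonically normalized. Thus (7.1) is compatible with conjugation and with passage to Levi subgroups.

We use two further known facts.

**(I7)** One has $m(\rho,\sigma_0)\in\frac12\mathbb Z$. See [Mœ, MR] for linear groups, and [GS1, HW] for metaplectic groups.

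**(I8)** In the cuspidal support of a discrete series, every $\rho_x$ satisfies $\rho\simeq\rho^*$ and $x\in m(\rho,\sigma_0)+\mathbb Z$.

For (I8), the proof of Proposition 3.1(3), with strict inequalities, shows that $\mathsf F$ takes discrete series to discrete series. Their weights are residual points [Op]. The list of residual points in [HO, §4] gives the assertion.

Write $\delta[a,b]$ for the unique irreducible subrepresentation of $\rho_b\times\rho_{b-1}\times\cdots\times\rho_a$. An empty segment is omitted.

### 7.2 Three lemmas

**Lemma 7.1.** *A noncuspidal discrete series $\delta$ embeds in some $\rho_x\rtimes\pi'$, where $\rho\simeq\rho^*$, $x>0$, and $\pi'$ is irreducible and tempered.*

*Proof.* Choose any embedding of this shape with $\pi'$ irreducible. Then $\rho\simeq\rho^*$ by (I8), and $x>0$ by Casselman's criterion.

Suppose $\pi'$ is not tempered. Then $\pi'\hookrightarrow\Delta\rtimes\pi''$ for a segment $\Delta$ with endpoints $a\le b$ and $a+b<0$. By (I7) and (I8), $a+b\le-1$. The Jacquet module of $\delta$ contains $\theta\otimes\pi''$ for some constituent $\theta$ of $\rho_x\times\Delta$.

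Since $a<0<x$, we have $x\ne a-1$. The theory of segments [Ze] leaves two possibilities:

- $\theta$ has $\Delta\otimes\rho_x$ in its Jacquet module;
- $x=b+1$ and $\theta=\delta[a,b+1]$.

Casselman's criterion requires $a+b>0$ in the first case and $a+b+1>0$ in the second. Both are impossible. ∎

**Lemma 7.2.** *In this situation, put $\Delta=\delta[\frac12-x,\,x-\frac12]$. Then $\Delta_s\rtimes\pi'$ is irreducible for $0\le s<\frac12$.*

*Proof.* Let $m=m(\rho,\sigma_0)$. The exponents $y_1,\dots,y_l$ of $\Delta$, where $l=2x$, lie in $m+\frac12+\mathbb Z$. The exponents $z$ of $\rho$ in the support of $\pi'$ lie in $m+\mathbb Z$.

For $0<s<\frac12$ the representation is standard. Its long intertwining operator is the restriction of a product of cuspidal rank one operators. Those belonging to $\Sigma$ have arguments
$$y_i+y_j+2s\notin\mathbb Z,\qquad y_i+s\pm z\notin\mathbb Z,\qquad y_i+s\notin\tfrac12\mathbb Z.$$
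They are all regular and invertible. Irreducibility follows from (I2).

For $s=0$, embed $\pi'$ in a representation $i(\omega)$ induced from a discrete series $\omega=\Delta^{(1)}\otimes\cdots\otimes\Delta^{(h)}\otimes\delta_0$. No $\Delta^{(j)}$ is isomorphic to $\Delta$. So the Weyl stabilizer of $\Delta\otimes\omega$ is the product of that of $\omega$ and the sign change on $\Delta$.

By multiplicativity, the function $j$ for $\Delta_s\otimes\delta_0$ equals, up to a unit at $s=0$,
$$\prod_{i<j}\frac{(y_i+y_j+2s)^2-1}{(y_i+y_j+2s)^2}\ \prod_i\frac{(y_i+s)^2-m^2}{(y_i+s)^2}.$$
There are $\lfloor l/2\rfloor$ pairs with sum $0$, and $\lfloor(l-1)/2\rfloor$ pairs with each of the sums $1$ and $-1$.

If $l$ is even, the first product has a double pole and the second is a unit. If $l$ is odd, the first product is a unit. In that case one $y_i$ is $0$ and $m\ne0$, so the second product has a double pole.

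In both cases the Plancherel factor of the sign change vanishes. Hence $\Delta\otimes\omega$ and $\omega$ have $R$-groups of the same order. By the Knapp–Stein theorem,
$$\dim\mathrm{End}(\Delta\rtimes i(\omega))=\dim\mathrm{End}(i(\omega)).$$
Thus $\Delta\rtimes\pi'$ is irreducible for every irreducible summand $\pi'$ of $i(\omega)$. ∎

**Lemma 7.3.** *Put $\Delta'=\delta[1-x,\,x-1]$. Then $\Delta'\rtimes\delta$ and $\Delta_{1/2}\rtimes\pi'$ have a common constituent.*

*Proof.* We have $\Delta_{1/2}=\delta[1-x,x]$. For $x=\frac12$ the claim is Lemma 7.1. Otherwise we show that the composite
$$\Delta'\rtimes\delta\ \hookrightarrow\ \Delta'\times\rho_x\rtimes\pi'\ \twoheadrightarrow\ \delta[1-x,x]\rtimes\pi'$$
is nonzero. The argument is that of Kang, Kashiwara, Kim and Oh, as used in [LM].

Let $Y=\mathsf F(\Delta'\otimes\rho_x\otimes\pi')$, an irreducible module for a Levi subgroup $L_0$. Let $L_1$ merge the last two factors of $L_0$, and let $L_2$ merge the first two. The injection comes from a nonzero submodule $U_1\subset Y\otimes_{\mathbb H_{L_0}}\mathbb H_{L_1}$. The kernel of the surjection comes from a proper submodule $U_2\subset Y\otimes_{\mathbb H_{L_0}}\mathbb H_{L_2}$.

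Take a nonzero element $\sum y_w\otimes t_w$ of $U_1$, where $w$ runs over representatives of $W_{\sigma,L_0}\backslash W_{\sigma,L_1}$. Since $L_1\cap L_2=L_0$, the cosets $W_{\sigma,L_2}w$ are distinct.

If the composite were zero, freeness of $\mathbb H$ over $\mathbb H_{L_2}$ would give $y_w\otimes1\in U_2$ for every $w$. As $Y$ is irreducible, $U_2$ would contain $Y\otimes1$. It would then be the whole induced module, a contradiction. ∎

### 7.3 Proof of Theorem A

By Theorem 6.3 and multiplicativity, it suffices to prove that all discrete series of general linear groups and of classical groups have sign $+1$.

*General linear groups.* We adapt Tadić's argument for Speh representations [Ta1]. Put $\mathrm{St}^{(n)}=\delta[\frac{1-n}2,\frac{n-1}2]$. The sign is $+1$ for $n\le1$. For $n\ge2$, the family
$$\mathrm{St}^{(n-1)}_s\times\mathrm{St}^{(n-1)}_{-s}$$
is irreducible and Hermitian for $0\le s<\frac12$. At $s=\frac12$ it has the constituent $\mathrm{St}^{(n)}\times\mathrm{St}^{(n-2)}$ [Ze]. Lemmas 4.3 and 5.2 give
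$$\mathrm{sg}(\mathrm{St}^{(n)})\,\mathrm{sg}(\mathrm{St}^{(n-2)})=\mathrm{sg}(\mathrm{St}^{(n-1)})^2=1.$$
The result follows by induction.

*Classical groups.* We use induction on the number of general linear factors in the cuspidal support. Cuspidal representations have sign $+1$.

For a noncuspidal discrete series $\delta$, take $\pi'$, $\Delta$ and $\Delta'$ as in §7.2. The tempered representation $\pi'$ has fewer factors. So $\mathrm{sg}(\pi')=1$, by the induction hypothesis and Lemma 4.3.

Consequently $\Delta\rtimes\pi'$ has sign $+1$. The family $\Delta_s\rtimes\pi'$ is irreducible and Hermitian for $0\le s<\frac12$, by Lemma 7.2 and the self-duality of $\Delta$. By Lemma 5.2, every constituent of $\Delta_{1/2}\rtimes\pi'$ has sign $+1$.

By Lemma 4.3, every constituent of $\Delta'\rtimes\delta$ has sign $\mathrm{sg}(\delta)$. Lemma 7.3 now gives $\mathrm{sg}(\delta)=1$. ∎

### 7.4 Proof of Theorem B

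Part (1) is Theorem 6.3(c).

For (2), write $\mathsf F\pi=X_1\otimes\cdots\otimes X_r$ according to (7.1). The Jacquet functor defining the $i$-th Jantzen component corresponds to restriction to a subalgebra containing all of $\mathbb H_i$. Hence that component corresponds to $X_i$. An outer tensor product of nonzero modules is unitarizable exactly when each factor is. Apply Theorem A.

For (3), the two lines have the same algebras, star operations and parabolic subalgebras. Compose the equivalences of Proposition 3.1, both for the classical groups and for their general linear factors, and apply Theorem A. ∎

## 8. Proof of Theorem C

Let $\xi(\phi,\chi)$ denote either of the two families
$$\pi^{\rm SO}(\phi,\chi)\qquad\text{or}\qquad\pi^{\rm Mp}(\phi,\chi\eta_\phi).$$
We show that they satisfy the same recursive rules. The use of Jacquet modules follows Mœglin's method, as adapted in [CL].

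### 8.1 Inputs from the Langlands correspondence

Both correspondences are compatible with Langlands quotients. For bounded $\phi$ and a bounded irreducible $\psi$, with corresponding discrete series $\mathrm{St}_\psi$, one has
$$\mathrm{St}_\psi\rtimes\xi(\phi,\chi)=\bigoplus_{\chi'\text{ extending }\chi}\xi(\phi\oplus\psi\oplus\psi^\vee,\chi').\tag{8.1}$$
See [Ar, Is, GS1]. The twist $\eta_\phi$ is compatible with restriction of characters, so it does not affect this formula.

Say that $\phi$ has *good parity* if all its irreducible summands are symplectic. Let $\mathcal S_\phi$ be its component group, and let $\Theta_\phi$ be its stable character on the split orthogonal group. A decomposition $\phi=\phi'\oplus\phi''$ gives an element $s=(1,-1)\in\mathcal S_\phi$. The character identities [Ar, Is, Luo1] are
$$\sum_\chi\chi(s)\,\pi^{\rm SO}(\phi,\chi)=\mathcal T(\Theta_{\phi'}\otimes\Theta_{\phi''}),$$
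$$\sum_\chi\chi(s)\,\pi^{\rm Mp}(\phi,\chi)=\epsilon(\tfrac12,\phi'')\,\widetilde{\mathcal T}(\Theta_{\phi'}\otimes\Theta_{\phi''}).$$
Here $\widetilde{\mathcal T}$ is the metaplectic transfer, and $\mathcal T$ is the sum of the transfers to $\mathrm{SO}(V^\pm)$ with their Kottwitz signs.

Fix a self-dual $\rho$ and $x>0$. Let $D$ be the operator on Grothendieck groups that extracts the coefficient of $\rho_x$ from the Jacquet module. Then
$$D\,\mathcal T=\mathcal T\,(D\otimes1+1\otimes D),\qquad D\,\widetilde{\mathcal T}=\widetilde{\mathcal T}\,(D\otimes1+\omega_\rho(-1)\,1\otimes D).$$
See [Xu, §6] and [MR] for the first identity, and [C, §3] for the second.

Put $a=2x+1$, and let $k\ge0$ be the multiplicity of $\rho\boxtimes S_a$ in $\phi$. Let $\phi_-$ be obtained by replacing every copy by $\rho\boxtimes S_{a-2}$, where $S_0=0$. Then
$$D^k\Theta_\phi=k!\,\Theta_{\phi_-},\qquad D^{k+1}\Theta_\phi=0.$$
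For discrete $\phi$ this is in [Xu, §7]. The case of good parity follows from (8.1) and the geometric lemma.

### 8.2 A common lowering rule

The formula
$$\epsilon(\tfrac12,\rho\boxtimes S_a)=\epsilon(\tfrac12,\rho)^a\det(-\mathrm{Frob}\mid\rho^{I_F})^{a-1}$$
gives, for symplectic $\rho\boxtimes S_a$ with $a\ge2$,
$$\frac{\epsilon(\frac12,\rho\boxtimes S_a)}{\epsilon(\frac12,\rho\boxtimes S_{a-2})}=\begin{cases}-1&\text{if }(\rho,a)=(\mathbf 1,2),\\ \omega_\rho(-1)&\text{otherwise.}\end{cases}$$
Multiplying the root numbers by $\eta$ removes exactly this exception. The ratio is then always $\omega_\rho(-1)$, which cancels the extra factor in $D\widetilde{\mathcal T}$.

There is a natural surjection $\mathcal S_\phi\to\mathcal S_{\phi_-}$. It sends the generator of $\rho\boxtimes S_a$ to that of $\rho\boxtimes S_{a-2}$, or to $1$ if $a=2$. Write it as $s\mapsto s_-$. Applying $D^k$ to the character identities gives, for both families,
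$$\sum_\chi\chi(s)\,D^k\xi(\phi,\chi)=k!\sum_{\chi_-}\chi_-(s_-)\,\xi(\phi_-,\chi_-).$$
By Fourier inversion,
$$D^k\xi(\phi,\chi)=\begin{cases}k!\,\xi(\phi_-,\chi_-)&\text{if $\chi$ descends to }\chi_-,\\0&\text{otherwise.}\end{cases}\tag{8.2}$$
Likewise $D^{k+1}\xi(\phi,\chi)=0$.

Call $(\phi,\chi)$ *lowerable at $(\rho,a)$* if $k\ge1$ and $\chi$ descends. In that case
$$\xi(\phi,\chi)\ \text{ is the unique irreducible subrepresentation of }\ \rho_x^{\times k}\rtimes\xi(\phi_-,\chi_-).\tag{8.3}$$
Indeed, (8.2) and Frobenius reciprocity give the embedding. Since $x\ne0$ and $D\xi(\phi_-,\chi_-)=0$, the geometric lemma shows that $D^k$ of the induced representation is $k!\,\xi(\phi_-,\chi_-)$. So only one constituent has $D^k\ne0$, and every irreducible subrepresentation has this property.

### 8.3 The equivalence

By (8.2), $\xi(\phi,\chi)$ is cuspidal exactly when $\phi$ is discrete and $(\phi,\chi)$ is nowhere lowerable. Thus the cuspidal representations of the two families have the same labels.

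They also have the same reducibility points. Let $\rho$ be self-dual.

- If $\rho$ occurs in $\phi$ with largest block $\rho\boxtimes S_b$, replace $b$ by $b+2$ and apply (8.3). This gives $m=(b+1)/2$.
- If $\rho$ is orthogonal and does not occur, add $\rho\boxtimes S_2$ with sign $+1$ and apply (8.3). This gives $m=\frac12$.
- If $\rho$ is symplectic and does not occur, (8.1) gives $m=0$.

In the last case we make the choice required in §7.1: in both families, take the summand of $\rho\rtimes\xi(\phi,\chi)$ with $\chi'(\rho\boxtimes S_1)=1$.

Corresponding cuspidal data now have the same algebra (7.1), with the same parabolic subalgebras. Proposition 3.1 gives an equivalence $\Psi$ from the finite length genuine representations of $\mathrm{Mp}(2n)$ to the product of the finite length categories of $\mathrm{SO}(V^\pm)$. It satisfies
$$\Psi(\theta\rtimes\pi)\simeq\theta\rtimes\Psi(\pi).$$
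By Theorem A, it preserves unitarizability in both directions.

It remains to show that $\Psi$ preserves the labels of the families $\xi$. We use induction on $n$. Compatibility with Langlands quotients reduces us to bounded $\phi$. The cases where (8.1) has a single summand reduce us further to good parity, with all multiplicities at most two. If $(\phi,\chi)$ is lowerable, (8.3) and the induction hypothesis apply. Otherwise there are three cases.

1. *No summand is repeated.* The representation is cuspidal, and its label is preserved by construction.

2. *Two different summands are repeated.* Removing either pair gives an instance of (8.1). The representation $\xi(\phi,\chi)$ is the only common constituent of the two induced representations, so its label is preserved.

3. *Exactly one summand is repeated.* Write $\phi=\phi_0\oplus2(\rho\boxtimes S_a)$, and let $\chi_0$ be the restriction of $\chi$. By (8.1), $\Psi$ preserves the set of the two labels extending $\chi_0$. If either is lowerable, $\Psi$ preserves that one, and hence both.

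   One of them is lowerable if $a\ge2$. The same holds if $a=1$ and $\rho$ occurs in $\phi_0$, at its smallest block there. It also holds if $\rho$ does not occur in $\phi_0$ and $(\phi_0,\chi_0)$ is lowerable.

   In the remaining case, $a=1$, $\rho$ does not occur in $\phi_0$, and $\xi(\phi_0,\chi_0)$ is cuspidal. The labels then agree by our choice of summands.

Thus $\Psi\big(\pi^{\rm Mp}(\phi,\chi\eta_\phi)\big)=\pi^{\rm SO}(\phi,\chi)$ for all $(\phi,\chi)$. Since $\eta_\phi^2=1$, this proves Theorem C. ∎
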